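\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{theorem}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\cH{{\cal H}}
\def\cN{{\cal N}}
\def\cO{{\cal O}}
\def\cR{{\cal R}}
\def\cZ{{\cal Z}}
\def\J{{\sf J}}
\def\m{{\bf m}}
\def\q{{\mathfrak q}}
\def\ve{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{remark}[theorem]{Remark}
}

\title{Thom polynomials for multisingularities\\ of maps of corank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classes of multisingularity strata of a holomorphic map are
governed by universal residual polynomials. We compute these
polynomials for maps of corank at most two and of any nonnegative
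relative dimension, for all multisingularities composed of points of
types $A_m$ and $I_{a,b}$. Their generating function is a series in
Jack polynomials acted on by an explicit heat operator. For
equidimensional maps it is a Coulomb gas integral. As an application
we obtain a de Jonqui\`eres formula for surfaces, whose coefficients
count graphs on the sphere, the projective plane, the torus and the
Klein bottle.
\end{abstract}

\section{Introduction}

In~\cite{KL} M.~Kazarian and S.~Lando studied families of functions on
nodal curves. The isolated singular points of such functions form two
series, $A_m$ and $I_{a,b}$. From the versal unfoldings of these
series they derived generating functions for the classes of all the
strata $A_{m_1,\dots,m_r}$, and hence formulas for double Hurwitz
numbers.

The total map of such a family has corank at most two, that is, the
kernel of its differential has dimension at most two at every point.
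The same holds for families of functions on curves with arbitrary
planar singularities, for families of maps defined on surfaces, and
for families of zero schemes of sections of vector bundles on
surfaces. Here there is no longer a list of local models to work
through. In the present paper we compute the multisingularity classes
for all generic maps of corank at most two and of any relative
dimension $\ell\ge0$. The multisingularity may contain any number of
points from both series.

For points of types $A_m$ the answer is a series in Jack polynomials
(Theorem~\ref{thA}). Its logarithm counts graphs on orientable and
nonorientable surfaces, so that Hurwitz numbers, which were the output
of the theory in~\cite{KL}, reappear as the coefficients of the
universal polynomials. Points of types $I_{a,b}$ are added by applying
the exponential of one second order differential operator with constant
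coefficients (Theorem~\ref{thI}). For $\ell=0$ the whole generating
function is the partition function of a Coulomb gas. The $A$-points
deform its external field and the $I$-points deform its pair
interaction (Corollary~\ref{gas}).

For maps of corank one, multiple point formulas were developed by
Kleiman~\cite{Kl}, Colley~\cite{Co} and others. In arbitrary corank,
their general shape was found by Kazarian~\cite{Kaz} and established
in the algebraic setting by Ohmoto~\cite{Oh}. Individual residual
polynomials can be found by Rim\'anyi's restriction method~\cite{Rim};
see~\cite{Kaz,MR}. The localization formulas of Feh\'er and
Rim\'anyi~\cite{FR} and the residue formulas of B\'erczi and
Szenes~\cite{BS,BS2} apply in all coranks, but they contain
equivariant multiplicities that have been computed only in particular
cases. To our knowledge, explicit formulas for all the strata
$A_{m_1,\dots,m_r}$ were previously available only in corank one and
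for nodal curves, and there was no general formula for strata with
several points of corank two.

We work on Hilbert schemes of points on a surface. Their use in
counting singular fibers goes back to Kleiman~\cite{Kl} and
G\"ottsche~\cite{Go}, and the reduction to toric surfaces follows
Ellingsrud, G\"ottsche and Lehn~\cite{EGL}. We rely on the description
of the cohomology of these schemes by creation operators and Jack
polynomials~\cite{Gr,Na,LQW,Na2}, and on the combinatorial theorem of
Chapuy and Do\l\c ega~\cite{CD}. Mozgovoy~\cite{Mo} has recently
expressed the numbers of~\cite{CD} as tautological integrals on the
same schemes. The main new step is Theorem~\ref{thH}, which gives the
classes of the loci of subschemes with several points of types
$I_{a,b}$. These loci have middle dimension. We determine them by
intersecting with symmetric powers of transversal curves, which
reduces the problem to a single node, where the Hilbert scheme was
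described by Ran~\cite{Ran}.

Multisingularities containing points of other types are not treated
here. For maps of corank three or more our formulas give the residual
polynomials of degree less than $3(\ell+3)$.

\section{Enumeration of pairs of curves with prescribed tangencies}

\subsection{Stratification of the space of pairs}

Let $S$ be a smooth complex projective surface with canonical
class~$K$, and let $L_1,L_2$ be line bundles on~$S$. Denote by
$h_1,h_2$ the hyperplane classes on the space $|L_1|\times|L_2|$ of
pairs of curves. A pair $(C_1,C_2)$ has the multisingularity
$A_{m_1,\dots,m_r}$, where $m_i\ge1$, if the scheme $C_1\cap C_2$ is
finite and has exactly $r$ nonreduced points, with local algebras
$\C[x]/(x^{m_i+1})$. For smooth curves these are tangencies of orders
$m_1,\dots,m_r$. The closure of the set of such pairs is the stratum
$\sigma_{m_1,\dots,m_r}$, of expected codimension $m_1+\dots+m_r$.

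We ask for the cohomology classes of these strata. If $C_1$ is smooth
and fixed, the answer is the classical formula of de Jonqui\`eres.
When both curves move, they acquire singularities of unbounded
complexity as the codimension grows.

A \emph{dessin} is a graph with black and white vertices, each edge
joining vertices of different colors, embedded in a closed connected
real surface so that all faces are discs. The surface need not be
orientable. The degree $\deg F$ of a face is half the number of its
sides. A dessin is \emph{rooted} if a corner at a black vertex is
chosen and oriented. For a real surface $\Sigma$, set
$$
M_\Sigma=\sum\frac{(-1)^{r-1}}{n}\,h_1^{v_1}h_2^{v_2}
\prod_F(\deg F)\,t_{\deg F-1}.
$$
The sum is over the homeomorphism classes of rooted dessins
on~$\Sigma$ without faces of degree one, and $n,r,v_1,v_2$ are the
numbers of edges, faces, black vertices and white vertices. We need
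the four series $M_{\rm sph}$, $M_{\rm proj}$, $M_{\rm tor}$,
$M_{\rm Kl}$ of the sphere, the projective plane, the torus and the
Klein bottle.

Recall that a line bundle is $q$-very ample if its sections surject
onto its restriction to every subscheme of length $q+1$.

\begin{theorem}\label{thJ}
If $L_1$ and $L_2$ are $q$-very ample, then in codimensions less
than $q/2$
\begin{multline*}
\log\Bigl(1+\sum[\sigma_{m_1,\dots,m_r}]\,t_{m_1}\cdots t_{m_r}\Bigr)
=\frac12\sum_{i,j=1}^2(L_i\cdot L_j)
\frac{\partial^2M_{\rm sph}}{\partial h_i\partial h_j}\\
+\sum_{i=1}^2(K\cdot L_i)\frac{\partial M_{\rm proj}}{\partial h_i}
+K^2(M_{\rm Kl}-M_{\rm tor})-\chi(S)M_{\rm tor}.
\end{multline*}
Here the sum on the left is over partitions, and $\chi(S)$ is the
topological Euler characteristic.
\end{theorem}

\subsection{The degrees of strata for plane curves}

The four series begin with
\begin{align*}
M_{\rm sph}&=h_1h_2\bigl((h_1+h_2)t_1+(h_1^2+3h_1h_2+h_2^2)t_2\\
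&\qquad\qquad-(2h_1^2+5h_1h_2+2h_2^2)t_1^2+\dots\bigr),\\
M_{\rm proj}&=h_1h_2\bigl(t_1+3(h_1+h_2)t_2-5(h_1+h_2)t_1^2+\dots\bigr),\\
M_{\rm tor}&=h_1h_2(t_2-t_1^2+\dots),\qquad
M_{\rm Kl}=h_1h_2(3t_2-4t_1^2+\dots).
\end{align*}
For plane curves of degrees $d_1,d_2$, put
$D=d_1\partial/\partial h_1+d_2\partial/\partial h_2$. The right-hand
side in Theorem~\ref{thJ} is then
$$
\tfrac12D^2M_{\rm sph}-3DM_{\rm proj}+9M_{\rm Kl}-12M_{\rm tor}.
$$
In codimension one we get the bidegree of the tact invariant,
$$
[\sigma_1]=d_2(2d_1+d_2-3)h_1+d_1(d_1+2d_2-3)h_2.
$$
The classes of codimension two are listed in the table; the
coefficients of $h_2^2$ follow by symmetry.
$$
{\renewcommand{\arraystretch}{1.5}
\begin{array}{|c|c|c|}
\hline &[\sigma_2]&\frac12[\sigma_1]^2-[\sigma_{1,1}]\\ \hline
h_1^2&3d_2(d_1+d_2-3)&d_2(6d_1+5d_2-15)\\
h_1h_2&3(d_1^2+d_2^2)+12d_1d_2&6(d_1^2+d_2^2)+20d_1d_2\\[-1ex]
&{}-18(d_1+d_2)+15&{}-30(d_1+d_2)+24\\ \hline
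\end{array}}
$$
The case $d_1=1$, $d_2=d$ is outside the range of the theorem, but it
provides a check. The coefficients of $h_1^2$ in $[\sigma_2]$ and
$[\sigma_{1,1}]$ become Pl\"ucker's numbers $3d(d-2)$ of flexes and
$\frac12d(d-2)(d^2-9)$ of bitangents.

\section{Universal formulas}

\subsection{Residual polynomials in corank two}

Let $f:X\to Y$ be a proper morphism of smooth complex quasiprojective
varieties with $\ell=\dim Y-\dim X\ge0$. We call $f$ \emph{generic} if
it is locally stable in the sense of Mather. Cohomology is taken with
rational coefficients, and degrees are complex codimensions.

A point of a finite scheme has type $A_m$, $m\ge0$, or $I_{a,b}$,
$a,b\ge2$, if its local algebra is
$$
\C[x]/(x^{m+1})\qquad\mbox{or}\qquad\C[x,y]/(xy,\,x^a+y^b),
$$
respectively. The lengths of these points are $m+1$ and $a+b$. Points
of types $A_m$ are called \emph{curvilinear}. A
\emph{multisingularity} $\eta$ is an unordered list of such types,
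and $|\eta|$ is its total length. We mark $A_m$ by a variable $t_m$
and $I_{a,b}$ by a variable $s_{a,b}=s_{b,a}$, and write $\m_\eta$
for the product of the variables over the list.

The stratum $\eta(Y)$ is the closure of the set of points of~$Y$ whose
fiber has type~$\eta$. For $\ell=0$ the reduced points of the fiber
are disregarded, and $A_0$ is not allowed in~$\eta$. The Chern classes
of the map are defined by $c(f)=f^*c(TY)/c(TX)$.

\begin{theorem}[\cite{Kaz,Oh}]\label{thK}
For each $\ell$ there is a series $\cR=\sum R_\eta\m_\eta$, whose
coefficients are polynomials in $c_1,c_2,\dots$, such that for every
generic map of relative dimension~$\ell$
$$
1+\sum_{\eta\ne\emptyset}[\eta(Y)]\,\m_\eta=\exp f_*\cR(c(f)).
$$
\end{theorem}

The $R_\eta$ are the \emph{residual polynomials}. Our aim is to
compute them after the substitution
\begin{equation}\label{sub}
1+c_1+c_2+\dots=
\frac{(1+\psi_1)\cdots(1+\psi_{\ell+2})}{(1+\nu_1)(1+\nu_2)}.
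\end{equation}
The kernel of this substitution is spanned by the Schur determinants
whose diagrams contain the rectangle with sides $3$ and $\ell+3$, and
these determinants are supported on the locus of corank at least
three (Pragacz~\cite{Pr}). The result of the substitution therefore
determines the value of $R_\eta$ on every map of corank at most two.
If $\deg R_\eta<3(\ell+3)$, it determines the polynomial $R_\eta$
itself. From now on $\cR$ denotes the substituted series.

In many cases~(\ref{sub}) holds literally. For a family of maps
defined on surfaces, the $\nu_i$ and $\psi_k$ are the Chern roots of
the relative tangent bundles of the source and the target. For a
family of functions on curves lying in a family of smooth surfaces,
the $\nu_i$ are the Chern roots of the surfaces, $\psi_1$ is the class
of the curves, and $\psi_2$ is the relative tangent class of the
target.

\subsection{The formulas}

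We identify a partition $\lambda$ with the set of exponents $(i,j)$ of
the monomials $x^iy^j$ such that $j\ge0$ and $0\le i<\lambda_{j+1}$.
Let $J^{(\alpha)}_\lambda$ be the integral Jack
polynomial~\cite[VI.10]{Mac}, written in terms of power sums, and put
$$
\J_\lambda(p_1,p_2,\dots)=\nu_2^{|\lambda|}
J^{(\alpha)}_\lambda(p_1/\nu_2,\,p_2/\nu_2,\dots),
\qquad\alpha=-\nu_1/\nu_2.
$$
Thus $\J_1=p_1$, $\J_2=p_1^2-\nu_1p_2$, $\J_{1,1}=p_1^2-\nu_2p_2$, and
in general
\begin{equation}\label{content}
\J_\lambda(u,u,u,\dots)=\prod_{(i,j)\in\lambda}(u-i\nu_1-j\nu_2).
\end{equation}
Denoting by $\rm a$ and $\rm l$ the arm and the leg of a box, set
\begin{align*}
e_\lambda&=\prod_{\Box\in\lambda}
\bigl(({\rm a}+1)\nu_1-{\rm l}\,\nu_2\bigr)
\bigl(({\rm l}+1)\nu_2-{\rm a}\,\nu_1\bigr),\\
w_\lambda&=\prod_{k=1}^{\ell+2}\ \prod_{(i,j)\in\lambda}
(\psi_k-i\nu_1-j\nu_2).
\end{align*}

\begin{theorem}\label{thA}
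The residual polynomials of the multisingularities $A_{m_1,\dots,m_r}$
are given by
$$
\frac{\psi_1\cdots\psi_{\ell+2}}{\nu_1\nu_2}\,\cR|_{s=0}=\log\cN_A,
\qquad
\cN_A=\sum_\lambda\frac{w_\lambda}{e_\lambda}\,
\J_\lambda(t_0,-2t_1,3t_2,-4t_3,\dots).
$$
For $\ell=0$ one sets $t_0=0$ on the right.
\end{theorem}

Take $\ell=0$. For $\psi_1=\nu_2$ only one-row diagrams contribute,
and for $\psi_1=\nu_1+\nu_2$ only hooks do. These two specializations
describe smooth curves and nodes, and they are the $A$- and
$I$-contributions of~\cite{KL}.

A \emph{constellation} is a graph embedded in a closed connected real
surface with all faces discs, whose vertices are colored by
$1,\dots,\ell+2$ so that the colors along the boundary of each face
repeat the period $1,2,\dots,\ell+2,\ell+1,\dots,2$. The degree of a
face is the number of periods, and a root is an oriented corner of
color~$1$. For $\ell=0$ these are dessins. Let $n$ be the sum of the
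degrees of the faces, $r$ the number of faces, $v_k$ the number of
vertices of color~$k$, and $\chi$ the Euler characteristic of the
surface. Chapuy and Do\l\c ega~\cite{CD} assign to each rooted
constellation an integer $\vartheta\ge0$, which vanishes exactly when
the surface is orientable.

\begin{corollary}\label{const}
We have
$$
\cR|_{s=0}=\sum\frac{(-1)^{r-1}}n\,\nu_2^{2-\chi}
\Bigl(-\frac{\nu_1+\nu_2}{\nu_2}\Bigr)^{\vartheta}
\prod_k\psi_k^{v_k-1}\prod_F(\deg F)\,t_{\deg F-1},
$$
where the sum is over rooted constellations, and $t_0=0$ if $\ell=0$.
\end{corollary}

For $\nu_1+\nu_2=0$ only orientable surfaces remain. The residual
polynomial of $A_{m_1,\dots,m_r}$ then counts coverings of the sphere
with $\ell+3$ branch points and with the profile
$(m_1+1,\dots,m_r+1)$ over one of them.

To include the points $I_{a,b}$, introduce the symmetric series
\begin{gather*}
s(x,y)=\sum_{a,b\ge2}s_{a,b}\,x^{a-1}y^{b-1},\\
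\Theta(x,y)=\log\bigl(1+(x-y)^2s(x,y)\bigr)
=\sum_{i,j\ge1}\Theta_{ij}\,x^iy^j,
\end{gather*}
and write $\partial_m=\partial/\partial t_m$.

\begin{theorem}\label{thI}
The residual polynomials of all multisingularities composed of points
$A_m$ and $I_{a,b}$ are given by
$$
\frac{\psi_1\cdots\psi_{\ell+2}}{\nu_1\nu_2}\,\cR=\log\cN,\qquad
\cN=\exp\Bigl(\frac{\nu_1\nu_2}2\sum_{i,j\ge1}
\Theta_{ij}\,\partial_{i-1}\partial_{j-1}\Bigr)\cN_A.
$$
For $\ell=0$ one sets $t_0=0$ after applying the operator.
\end{theorem}

The operator preserves the total length of a monomial, so each
coefficient of $\cN$ is a finite sum.

In the next two corollaries $\ell=0$, and we keep $t_0$ in $\cN$ and
$\cN_A$ as an auxiliary variable.

\begin{corollary}\label{gas}
Let $N$ be a positive integer, let $\theta,\gamma>0$, and put
$$
\nu_1=-1,\qquad\nu_2=\theta,\qquad\psi_1=N\theta,\qquad
\psi_2=\gamma+(N-1)\theta.
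$$
Then, as formal series in $t$ and $s$,
$$
\cN=\frac1C\int_{\R_+^N}\prod_ix_i^{\gamma-1}
e^{-x_i-\sum_mt_mx_i^{m+1}}
\prod_{i<j}\Bigl(\frac1{(x_i-x_j)^2}+s(x_i,x_j)\Bigr)^{-\theta}dx,
$$
where $C$ is the value of the integral at $t=s=0$.
\end{corollary}

Up to a common factor these values of the parameters are Zariski
dense. The coefficients of $\cN$ are homogeneous, so the integral
determines them.

\begin{corollary}\label{rec}
The series $\rho=\frac{\nu_1\nu_2}{\psi_1\psi_2}\log\cN_A$ satisfies,
for every $k\ge0$ and with $\partial_{-1}=0$,
\begin{multline*}
\partial_k\rho+\sum_{m\ge0}(m+1)t_m\partial_{k+m}\rho
=\delta_{k,0}+\bigl(\psi_1+\psi_2-k(\nu_1+\nu_2)\bigr)\partial_{k-1}\rho\\
+\sum_{i+j=k-2}\bigl(\psi_1\psi_2\,\partial_i\rho\,\partial_j\rho
+\nu_1\nu_2\,\partial_i\partial_j\rho\bigr).
\end{multline*}
\end{corollary}

This is a recursion on the total length. Its first steps give
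\begin{multline*}
\rho=t_0-\tfrac12t_0^2+c_1(t_1-2t_0t_1)+(c_1^2+c_2)(t_2-3t_0t_2)\\
-(2c_1^2+c_2)t_1^2+\dots,
\end{multline*}
where we show the monomials needed for the following check. The
coefficient of $s_{2,2}$ in the operator of Theorem~\ref{thI} is
$\nu_1\nu_2(\partial_0\partial_2-\partial_1^2)$. Hence
$$
R_{I_{2,2}}=\psi_1\psi_2\,c_2+\nu_1\nu_2(c_1^2-c_2)
=\prod_{i,k=1}^2(\psi_k-\nu_i)=c_2^2-c_1c_3,
$$
which is the Porteous formula for the locus of corank two.

\section{Proofs}

\subsection{Cycles on Hilbert schemes}

Let $S^{[n]}$ be the Hilbert scheme of subschemes of length $n$ of a
smooth surface~$S$. It is smooth of dimension $2n$. By Brian\c con's
theorem~\cite{Br}, the subschemes of length $k$ supported at a given
point form an irreducible variety of dimension $k-1$, in which the
curvilinear ones are open and dense. It follows that
\begin{equation}\label{dim}
\dim\{Z\in S^{[n]}:\ Z\mbox{ has at most $j$ curvilinear points}\}
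\le n+j.
\end{equation}

Denote by $\Xi_\eta\subset S^{[|\eta|]}$ the closure of the set of
subschemes of type~$\eta$. Here $A_0$ is always allowed. We put
$\cZ(S)=\sum_\eta[\Xi_\eta]\m_\eta$, with the empty list
contributing~$1$.

The creation operator $\q_k(\beta)$ is defined by the correspondence
of pairs $Z\subset Z'$ whose lengths differ by $k$ and which differ
at a single point, this point lying on the cycle~$\beta$. Let a
two-dimensional torus act on $\C^2$ with tangent weights
$\nu_1,\nu_2$, and put $\F=\Q(\nu_1,\nu_2)$. We use the following
facts~\cite{Gr,Na,LQW,Na2}.

\medskip
(a) The direct sum of the localized equivariant cohomology groups of
all $(\C^2)^{[n]}$ is $\F[p_1,p_2,\dots]$, and $\q_k(1)$ is
multiplication by $p_k/\nu_1\nu_2$. With respect to the intersection
pairing, the adjoint of $p_k$ is
$(-1)^{k-1}k\,\nu_1\nu_2\,\partial/\partial p_k$. Thus
\begin{equation}\label{eval}
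\Bigl\langle G,\ \exp\sum_k\frac{(-1)^{k-1}}k\,
\frac{u_kp_k}{\nu_1\nu_2}\Bigr\rangle=G(u_1,u_2,\dots).
\end{equation}

(b) The fixed point of the torus given by the monomial ideal with
staircase $\lambda$ has class $\J_\lambda$, and the Euler class of the
tangent space at this point is $e_\lambda$.

\smallskip
(c) For a smooth curve $C\subset S$,
$$
\sum_nz^n[C^{[n]}]=\exp\Bigl(\sum_k\frac{(-1)^{k-1}}kz^k\q_k(C)\Bigr)1.
$$
This is an equality of cycles on the set of subschemes supported
on~$C$.

\medskip
Both theorems of Sec.~3.2 will be deduced from the following one.

\begin{theorem}\label{thH}
For $S=\C^2$ we have
$$
\cZ=\exp\frac1{\nu_1\nu_2}\Bigl(\sum_{k\ge1}t_{k-1}p_k
+\frac12\sum_{i,j\ge1}\Theta_{ij}\,p_ip_j\Bigr).
$$
\end{theorem}

We shall pass between $\C^2$ and the quadric $\P^1\times\P^1$. The
torus has four fixed points $P$ on the quadric, with tangent weights
$(\pm\nu_1,\pm\nu_2)$. Near a fixed subscheme, the Hilbert scheme is a
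product of the Hilbert schemes of neighborhoods of these points. The
cycle $\Xi_\eta$ is there the reduced union of the products of local
cycles, taken over all ways to divide $\eta$ into four lists. By
localization, the cohomology of the Hilbert schemes of the quadric is
therefore the tensor product of four copies of $\F[p_1,p_2,\dots]$,
and
\begin{equation}\label{factor}
\cZ(\P^1\times\P^1)=\bigotimes_P\cZ_P,\qquad
\q_k(\beta)=\sum_P\beta|_P\;\q_k(1)_P.
\end{equation}
The subscript $P$ refers to the copy of $\C^2$ at~$P$.

Give the line bundle $L_j=\cO(a_j,b_j)$ an independent weight $w_j$ at
the fixed point with tangent weights $(\nu_1,\nu_2)$. Its weights at
the points with tangent weights $(-\nu_1,\nu_2)$, $(\nu_1,-\nu_2)$,
$(-\nu_1,-\nu_2)$ are then
$$
w_j-a_j\nu_1,\qquad w_j-b_j\nu_2,\qquad w_j-a_j\nu_1-b_j\nu_2.
$$
For $g\in\F[w_1,\dots,w_N]$, let $g_P$ be the result of substituting
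in $g$ the weights of the tangent plane and of $L_1,\dots,L_N$ at~$P$.

\begin{lemma}\label{sep}
If $\sum_Pg_P=0$ for all sufficiently large $a_j,b_j$, then $g$ has
degree at most one in $w_1,\dots,w_N$.
\end{lemma}

Indeed, the sum is a polynomial in the $a_j,b_j$, so it vanishes
identically. Apply $\partial^2/\partial a_i\partial b_j$. Only the
term of the last fixed point survives, and it shows that
$\partial^2g/\partial w_i\partial w_j=0$ for all $i$ and~$j$.

\subsection{Proof of Theorem~\ref{thH}}

\paragraph{Dimensions.}
Let $Z$ be given by the ideal $(xy,x^a+y^b)$, let $n=a+b$, and let
$\mathfrak m$ be the maximal ideal of $\cO_Z$. Perturbing the two
equations identifies the tangent space to the Hilbert scheme at $Z$
with $\cO_Z\oplus\cO_Z$. The subschemes of type $I_{a,b}$ form one
orbit of the coordinate changes. The tangent space $U$ to this orbit
is the submodule generated by
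$$
(y,\,ax^{a-1})\qquad\mbox{and}\qquad(x,\,by^{b-1}).
$$
The projection of $U$ to the first summand has image $\mathfrak m$,
and its kernel is spanned by $(0,x^a)$. Hence $\dim U=n$. The
subschemes of type $A_{k-1}$ depend on $k+1$ parameters. So, if $\eta$
contains $r$ curvilinear points, then $\Xi_\eta$ is irreducible of
dimension $|\eta|+r$.

Moreover, \emph{every $Z\in\Xi_\eta$ has at most $r$ curvilinear
points}. Indeed, being curvilinear is an open condition, so a
curvilinear point of $Z$ is a limit of curvilinear points only.

\paragraph{Adding a curvilinear point.}
Let $\eta'$ be obtained from $\eta$ by adding $A_{k-1}$. The class
$\q_k(1)[\Xi_\eta]$ has dimension $|\eta'|+r+1$. It is the direct
image of a class on the set of pairs $Z\subset Z'$ with
$Z\in\Xi_\eta$.

Consider the closed subset of pairs for which the new point lies in
the support of~$Z$. For them $Z'$ has at most $r$ curvilinear points.
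By~(\ref{dim}) the image of this subset has dimension at most
$|\eta'|+r$, so it contributes nothing. On the complement the
correspondence is flat over the Hilbert scheme of the $Z$, and our
class is the reduced inverse image of $\Xi_\eta$. This inverse image
maps onto a dense subset of $\Xi_{\eta'}$, with degree equal to the
number of occurrences of $A_{k-1}$ in~$\eta'$. We conclude that
$\q_k(1)\cZ=\partial_{k-1}\cZ$, whence
$$
\cZ=\exp\Bigl(\frac1{\nu_1\nu_2}\sum_kt_{k-1}p_k\Bigr)\cZ^I,\qquad
\cZ^I=\cZ|_{t=0}.
$$

It remains to compute $\cZ^I$. From now on $\eta$ consists of
$I$-points only. Then $\Xi_\eta$ has middle dimension, and its
elements have no curvilinear points.

\paragraph{Intersection with a node.}
Let $\Lambda_i\subset(\C^2)^{[n]}$ be the closure of the set of
reduced subschemes with $i$ points on the $x$-axis and $n-i$ points on
the $y$-axis. A subscheme in $\Xi_\eta\cap\Lambda_i$ lies on the curve
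$xy=0$ and has no curvilinear points, so it is supported at the
origin. The intersection is thus compact, and the intersection number
is defined. We claim that
\begin{equation}\label{node}
\sum_\eta\sum_i(\Xi_\eta\cdot\Lambda_i)\;\m_\eta\,z_1^iz_2^{|\eta|-i}
=1+(z_1-z_2)^2s(z_1,z_2).
\end{equation}

Suppose first that $\eta$ has two or more points, and let
$Z_0\in\Xi_\eta\cap\Lambda_i$. Since the universal subscheme is flat,
the ideal of every $Z$ near $Z_0$ contains a function close to $xy$.
This function has exactly one critical point near the origin. But
each noncurvilinear point of $Z$ is a critical point of it. Hence no
subscheme near $Z_0$ has type~$\eta$, which is a contradiction. So
the intersection is empty.

Now let $\eta=I_{a,b}$ and $n=a+b$. Denote by $\cH\subset(\C^2)^{[n]}$
the relative Hilbert scheme of the family $xy=\ve$. According to
Ran~\cite{Ran}, it is smooth of dimension $n+1$, and the divisor
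$\ve=0$ is $\Lambda_0+\dots+\Lambda_n$. The subschemes supported at
the origin form a chain of rational curves $E_1,\dots,E_{n-1}$, where
$E_c$ is the closure of the family of ideals $(xy,\,y^{n-c}-ux^c)$,
$u\ne0$.

Near the point $E_c\cap E_{c+1}$, the scheme $\cH$ is parameterized by
the ideals
$$
\bigl(xy-uv,\ \ xA(x)-vB(y),\ \ yB(y)-uA(x)\bigr),
$$
where $A$ and $B$ are monic polynomials of degrees $c$ and $n-c-1$. In
this chart $\Lambda_c=\{v=0\}$, $\Lambda_{c+1}=\{u=0\}$, and the
curves $E_c$, $E_{c+1}$ are the $u$- and $v$-axes. Consequently, for
$2\le c\le n-2$ the curve $E_c$ lies in $\Lambda_c$, meets each of
$\Lambda_{c\pm1}$ transversally once, and misses the other divisors.
Since $\sum\Lambda_i$ is principal, we get in~$\cH$
\begin{equation}\label{chain}
\sum_i(E_c\cdot\Lambda_i)\,z_1^iz_2^{n-i}
=(z_1-z_2)^2z_1^{c-1}z_2^{n-c-1}.
\end{equation}

The intersection $\Xi_\eta\cap\cH$ lies in the chain, and all its
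components have dimension at least $n+(n+1)-2n=1$. So it is a union of
some of the $E_c$. The generic points of $E_1$ and $E_{n-1}$ are
curvilinear. The generic point of any other $E_c$ has type
$I_{c,n-c}$, and distinct types of length $n$ are distinct orbits of
the same dimension. Hence $\Xi_\eta\cap\cH=E_a\cup E_b$.

At a generic point of $E_a$, the tangent space to $\cH$ is
$\C\oplus\cO_Z$. Together with $U$ it spans $\cO_Z\oplus\cO_Z$, so the
intersection is transversal there; the same holds for $E_b$. Thus
$\Xi_\eta\cdot\cH$ equals $E_a+E_b$ for $a\ne b$, and $E_a$ for $a=b$.
Now~(\ref{node}) follows from~(\ref{chain}).

\paragraph{Intersection with several curves.}
On $S=\P^1\times\P^1$ choose generic curves $C_1,\dots,C_N$ in very
ample linear systems $|L_1|,\dots,|L_N|$. They are smooth, and their
union has only transversal double points. Let
$\Lambda_{n_1,\dots,n_N}$ be the closure of the set of reduced
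subschemes with $n_i$ points on~$C_i$. Then
\begin{equation}\label{vertex}
\Lambda:=\sum z_1^{n_1}\cdots z_N^{n_N}[\Lambda_{n_1,\dots,n_N}]
=\exp\Bigl(\sum_{i,k}\frac{(-1)^{k-1}}kz_i^k\,\q_k(C_i)\Bigr)1.
\end{equation}
Indeed, in length $n$ both sides are $n$-dimensional cycles on the set
of subschemes supported on $\bigcup C_i$. By Brian\c con's theorem,
the subschemes whose support contains a double point form a set of
dimension less than~$n$. It therefore suffices to remove the double
points. After that the curves are disjoint, and~(\ref{vertex}) is the
product of the equalities~(c) for the individual curves.

A subscheme lying in both $\Xi_\eta$ and $\Lambda_{n_1,\dots,n_N}$ is
supported at the double points. Near such subschemes both cycles are
sums of products of local cycles, one factor for each double point.
Hence~(\ref{node}) gives
$$
\langle\cZ^I(S),\Lambda\rangle=\prod_{i<j}
\bigl(1+(z_i-z_j)^2s(z_i,z_j)\bigr)^{L_i\cdot L_j}.
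$$

The same intersection numbers can be computed equivariantly, lifting
the classes $C_i$ in~(\ref{vertex}) to the equivariant classes
$c_1(L_i)$. For a polynomial $G$ in the $p_k$, denote by
$\overline G$ the result of the substitution
$p_k=\sum_{i=1}^Nw_iz_i^k$. By~(\ref{eval}) and~(\ref{factor}) the
pairing is $\prod_P(\overline{\cZ^I})_P$. Taking logarithms, we obtain
$$
\sum_P\bigl(\overline{\log\cZ^I}\bigr)_P
=\sum_{i<j}(L_i\cdot L_j)\,\Theta(z_i,z_j).
$$
The series $G^0=\frac1{2\nu_1\nu_2}\sum\Theta_{ij}p_ip_j$ satisfies
the same equation in place of $\log\cZ^I$. This follows from the
localization formula for $L_i\cdot L_j$ and from $\Theta(z,z)=0$.

Put $G=\log\cZ^I-G^0$. By Lemma~\ref{sep}, applied to the coefficient
of each monomial in $s$ and $z$, the series $\overline G$ has degree at
most one in the $w_i$. This holds for every $N$, and the sums
$\sum_{i=1}^Nw_iz_i^k$, $k=1,\dots,N$, are algebraically independent.
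Hence $G$ has degree at most one in the $p_k$. It has no constant
term, so $G=\sum g_kp_k$.

Finally, substitute $p_k=\nu_2z^k$. The series $G^0$ vanishes, since
$\Theta(z,z)=0$. By~(\ref{content}), so does every $\J_\lambda$ with
more than one row. For nonempty $\eta$ the class $[\Xi_\eta]$ is a
linear combination of the classes of the fixed points lying in
$\Xi_\eta$. These are not curvilinear, so they have more than one row.
Thus $\cZ^I$ becomes~$1$, and $\sum g_k\nu_2z^k=0$. We conclude that
$G=0$, which proves Theorem~\ref{thH}.

\subsection{Proof of Theorems~\ref{thA} and~\ref{thI}}

Let $S$ be a smooth projective surface, and let
$W=L_1\oplus\dots\oplus L_{\ell+2}$ be a sum of $q$-very ample line
bundles, $q\ge2$. Suppose that a torus acts on $S$ and on the $L_k$.
Put
$$
V=H^0(S,W),\qquad X=\{(x,\sigma)\in S\times V:\ \sigma(x)=0\}.
$$
The variety $X$ is smooth, and the projection $f:X\to V$ is proper of
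relative dimension~$\ell$. Its Chern classes are given by~(\ref{sub}),
where $\psi_k=c_1(L_k)$ and $\nu_1,\nu_2$ are the Chern roots of~$S$.
We compute the equivariant classes of its strata in two ways.

\paragraph{First computation.}
We show that $f$ is generic outside a subset of codimension at least
$q/2$. Let $Z_\sigma$ be the zero scheme of~$\sigma$, with its isolated
reduced points deleted if $\ell=0$. If $Z_\sigma$ is finite of length
less than~$q$, then $V$ surjects onto $W|_{Z_\sigma}$. By Mather's
infinitesimal criterion~\cite{Ma}, the map $f$ is then stable
over~$\sigma$.

Otherwise $\sigma$ vanishes on a subscheme of length $n\in\{q,q+1\}$,
which for $\ell=0$ can be chosen without reduced points. Such a
subscheme imposes $(\ell+2)n$ independent conditions on~$\sigma$. It
depends on at most $2n$ parameters, and on at most $3n/2$ parameters
if it has no reduced points. In all cases these sections form a set
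of codimension at least $q/2$.

Remove the closure of this set, and apply Theorem~\ref{thK} to finite
dimensional approximations of the Borel construction. In degrees less
than $q/2$ we get
\begin{equation}\label{first}
1+\sum_{\eta\ne\emptyset}[\eta(V)]\,\m_\eta
=\exp\int_S\psi_1\cdots\psi_{\ell+2}\,\cR.
\end{equation}

\paragraph{Second computation.}
Fix $\eta$, put $n=|\eta|$, and let $q$ be large. Denote by $W^{[n]}$
the bundle on $S^{[n]}$ with fibers $H^0(Z,W|_Z)$. The pairs
$(Z,\sigma)\in\Xi_\eta\times V$ with $\sigma|_Z=0$ form a vector
subbundle with quotient $W^{[n]}$.

A generic $Z\in\Xi_\eta$ is locally defined by two equations, and
$I_Z\otimes W$ is generated by its sections. So a generic section
vanishing on $Z$ generates the ideal $I_Z$ near $Z$ and is transversal
to zero elsewhere. For such a section $Z_\sigma=Z$, and $Z$ is the
only element of $\Xi_\eta$ on which it vanishes. (For $\ell=0$ we use
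the fact that the elements of $\Xi_\eta$ have no reduced points.)
Hence the subbundle projects birationally onto $\eta(V)$, and
$$
[\eta(V)]=\int_{\Xi_\eta}e(W^{[n]}).
$$

Now take $S=\P^1\times\P^1$. On $\C^2$, the Euler class of $W^{[n]}$
restricts to $w_\lambda$ at the fixed point~$\lambda$. By~(b), the sum
of these Euler classes over all $n$ is
$$
\tau=\sum_\lambda\frac{w_\lambda}{e_\lambda}\,\J_\lambda.
$$
By~(\ref{factor}), the left-hand side of~(\ref{first}) equals
$\prod_P\langle\cZ,\tau\rangle_P$, with $t_0=0$ if $\ell=0$.

Theorem~\ref{thH} and formula~(\ref{eval}) give
$\langle\cZ,\tau\rangle|_{s=0}=\cN_A$. Since multiplication of $\cZ$
by $p_k$ coincides with the action of $\nu_1\nu_2\,\partial_{k-1}$,
they also give
\begin{equation}\label{pair}
\langle\cZ,\tau\rangle=\cN.
\end{equation}

\paragraph{Comparison.}
Take logarithms in~(\ref{first}) and compute the integral by
localization. We see that every coefficient $g$ of the series
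$$
\log\cN-\frac{\psi_1\cdots\psi_{\ell+2}}{\nu_1\nu_2}\,\cR
$$
(with $t_0=0$ if $\ell=0$) satisfies $\sum_Pg_P=0$ for all
sufficiently ample $L_k$. By Lemma~\ref{sep}, $g$ has degree at most
one in the $\psi_k$. On the other hand, $w_\lambda$ is divisible by
$\psi_1\psi_2$ for every nonempty~$\lambda$, so $g$ is divisible by
$\psi_1\psi_2$. Hence $g=0$. This proves Theorem~\ref{thI}, and
Theorem~\ref{thA} is its case $s=0$.

\subsection{Proof of the corollaries and of Theorem~\ref{thJ}}

Let $j_\lambda=(-1)^{|\lambda|}\nu_2^{-2|\lambda|}e_\lambda$; this is
the square norm of $J^{(\alpha)}_\lambda$. The main theorem
of~\cite{CD}, with all but one of the profiles recorded only by their
numbers of parts, states that
\begin{multline*}
\alpha\log\sum_\lambda\frac{z^{|\lambda|}}{j_\lambda}\,
J^{(\alpha)}_\lambda(P_1,P_2,\dots)
\prod_{k=1}^{\ell+2}J^{(\alpha)}_\lambda(u_k,u_k,\dots)\\
=\sum\frac{z^n}n(\alpha-1)^\vartheta\prod_FP_{\deg F}\prod_ku_k^{v_k},
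\end{multline*}
where the last sum is over rooted constellations. Under the
substitution
$$
z=-\nu_2^{\ell+1},\qquad u_k=\psi_k/\nu_2,\qquad
P_k=(-1)^{k-1}k\,t_{k-1}/\nu_2,
$$
the sum over $\lambda$ becomes $\cN_A$. Since
$\chi=\sum v_k-(\ell+1)n+r$ and $\nu_1\nu_2/\alpha=-\nu_2^2$,
Corollary~\ref{const} follows.

\medskip
To prove Corollary~\ref{gas}, consider the probability measure on
$\R_+^N$ proportional to
$\prod x_i^{\gamma-1}e^{-x_i}\prod_{i<j}|x_i-x_j|^{2\theta}dx$. By the
Laguerre limit of Kadell's integral~\cite{Kad}, the mean value of the
symmetric polynomial $J^{(1/\theta)}_\lambda$ in $x_1,\dots,x_N$ is
its value at $x_1=\dots=x_N=1$ multiplied by
$$
\prod_{(i,j)\in\lambda}\bigl(\gamma+(N-1-j)\theta+i\bigr).
$$
Put $p_k=\theta\sum x_i^k$. In view of~(\ref{content}), the mean value
of $\J_\lambda$ is then $w_\lambda=\langle\J_\lambda,\tau\rangle$. So
pairing with $\tau$ is the same as taking the mean value. The series
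of Theorem~\ref{thH} becomes
$$
\cZ=\exp\Bigl(-\sum_{i,m}t_mx_i^{m+1}
-\theta\sum_{i<j}\Theta(x_i,x_j)\Bigr),
$$
and the corollary follows from~(\ref{pair}).

\medskip
Now set $s=0$ in this integral, multiply the integrand by $x_i^{k+1}$,
differentiate with respect to $x_i$, and sum over~$i$. The result has
zero integral. With $P_k=\sum x_i^k$, this says that the quantity
$$
(k+\gamma)P_k-P_{k+1}-\sum_m(m+1)t_mP_{k+m+1}
+\theta\Bigl(\sum_{i+j=k}P_iP_j-(k+1)P_k\Bigr)
$$
has zero mean with respect to the integrand. Here $P_0=N$, and
inserting $P_j$ with $j\ge1$ amounts to applying $-\partial_{j-1}$.
Substituting $\cN_A=\exp(\psi_1\psi_2\rho/\nu_1\nu_2)$ gives the
equation of Corollary~\ref{rec} for the values of the parameters in
Corollary~\ref{gas}. By homogeneity and density it holds identically.

\medskip
For Theorem~\ref{thJ}, use~(\ref{first}) with $\ell=0$. Let the torus
act trivially on $S$ and rescale $L_1,L_2$ with weights $h_1,h_2$.
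Then $\psi_k=h_k+L_k$, and the equivariant classes of the strata in
$V$ restrict to their classes in $|L_1|\times|L_2|$. By
Corollary~\ref{const}, the dessins of Euler characteristic $\chi$ give
the part of $\psi_1\psi_2\cR|_{s=0}$ of degree $2-\chi$ in
$\nu_1,\nu_2$. Only $\chi\ge0$ contributes to the integral over~$S$.

Each of these parts is a symmetric polynomial in $\nu_1,\nu_2$. At
$(\nu_1,\nu_2)=(-1,1)$ it counts the orientable dessins, and at
$(-2,1)$ it counts all dessins. In degrees at most two these values
determine it, and we find
\begin{multline*}
\psi_1\psi_2\cR|_{s=0}=M_{\rm sph}-(\nu_1+\nu_2)M_{\rm proj}\\
+(\nu_1+\nu_2)^2(M_{\rm Kl}-M_{\rm tor})-\nu_1\nu_2M_{\rm tor}+\dots,
\end{multline*}
where the series $M$ are evaluated at $(\psi_1,\psi_2)$. Since
$\nu_1+\nu_2=-K$ and $\int_S\nu_1\nu_2=\chi(S)$, expanding in powers
of $L_1,L_2$ and integrating over $S$ completes the proof.

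\end{document}
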